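# Profinite Isomorphisms of Irreducible Mapping Tori are Discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the mapping torus of an irreducible atoroidal endomorphism of a free group, for instance an irreducible nonsurjective one. We prove that a free-by-cyclic group, or a cubulated hyperbolic group of cohomological dimension two, with the same finite quotients as $G$ is isomorphic to $G$. In fact, up to conjugation, every isomorphism of the profinite completions comes from an isomorphism of the groups. It follows that $\mathrm{Out}(\widehat G)=\mathrm{Out}(G)$, and that finite quotients of $\mathrm{Out}(F_n)$ separate the conjugacy class of an atoroidal fully irreducible element from every other class.

## 1. Introduction

Mapping tori of irreducible endomorphisms of free groups behave much like fibred hyperbolic 3-manifold groups. Mutanguha proved that they are word-hyperbolic when the endomorphism is nonsurjective [Mu20]. He then showed that irreducibility is a property of the group and not of the chosen presentation [Mu21]. We ask how much of the group can be recovered from its finite quotients, that is, from its profinite completion $\widehat G$.

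Liu showed that only finitely many finite-volume hyperbolic 3-manifolds share a given profinite completion [Liu23]. For free-by-cyclic groups, Bridson–Reid–Wilton studied fibres of rank two [BRW17]. The closest result to ours is due to Hughes–Kudlinska [HK25]: an irreducible free-by-cyclic group with first Betti number one is determined *up to finite ambiguity* among irreducible free-by-cyclic groups. In the hyperbolic case, we remove the ambiguity, the restriction on the Betti number, and the irreducibility assumption on the second group. We also allow nonsurjective endomorphisms.

**Theorem 6.1.** *Let $\phi:F\to F$ be an irreducible atoroidal endomorphism and $G=F*_\phi$. Let $H$ be a free-by-cyclic group or a cubulated hyperbolic group of cohomological dimension two. If $\Phi:\widehat G\to\widehat H$ is an isomorphism, then $\Phi(G)=kHk^{-1}$ for some $k\in\widehat H$. In particular, $G\cong H$.*

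The terms are defined in Section 2. Irreducible nonsurjective endomorphisms are atoroidal, and their mapping tori qualify both as $G$ and as $H$. So the theorem applies, for example, to the Sapir group, the mapping torus of $(a,b)\mapsto(ab,ba)$.

**Corollary 6.2.** *For $G$ as above, the natural map $\mathrm{Out}(G)\to\mathrm{Out}(\widehat G)$ is an isomorphism. If $\widehat G$ is the profinite completion of the mapping torus of an automorphism $\phi'$, then $\phi'$ is irreducible and atoroidal.*

**Corollary 6.3.** *Let $\phi,\phi'\in\mathrm{Out}(F)$, with $\phi$ atoroidal and fully irreducible. If they are conjugate in $\mathrm{Out}(F/K)$ for every characteristic finite index subgroup $K\le F$, then they are conjugate in $\mathrm{Out}(F)$.*

Irreducibility cannot be dropped from Theorem 6.1, since reducible mapping tori can have profinite Dehn twists (Example 6.4). These twists do not change the isomorphism type, and we leave the following open.

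**Problem 1.1.** *Is every hyperbolic free-by-cyclic group determined among free-by-cyclic groups by its finite quotients? Is the group $G$ of Theorem 6.1 determined among all finitely generated residually finite groups?*

The proof follows Liu's plan at the start: control $\Phi$ on first homology, then use twisted Lefschetz numbers to match periodic orbits. Hughes–Kudlinska adapted this plan to free-by-cyclic groups. Liu controls homology up to a unit of $\widehat{\mathbb Z}$, using the Thurston norm and 3-manifold topology. We obtain exact integrality by an arithmetic argument.

**Theorem 4.5.** *Let $G$ be free-by-cyclic with atoroidal fully irreducible monodromy, and let $H$ be finitely presented. Every isomorphism $\widehat G\to\widehat H$ carries $H_1(G;\mathbb Z)/\mathrm{torsion}$ onto $H_1(H;\mathbb Z)/\mathrm{torsion}$.*

Matching periodic orbits shows that many elements of $\Phi(G)$ are conjugate into $H$, each by its own conjugator. Connectedness of Whitehead graphs implies that these elements include a semigroup that generates $\Phi(G)$. The last step produces a single conjugator, and it has nothing to do with mapping tori.

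**Theorem 5.1.** *Let $H$ be a torsion-free nonelementary cubulated hyperbolic group. Let $S\subset\widehat H$ be a subsemigroup that generates a finitely generated dense subgroup $G$. If each element of $S$ is conjugate into $H$, then a finite index subgroup of $G$ is conjugate into $H$.*

The use of Kummer theory in Section 4 comes from the support problem [CS97]. Recovering algebraic structure from a subvariety of an abstract group is in the spirit of [Zi14]. Section 5 relies on the profinite malnormality theorem of Wilton–Zalesskii [WZ17]. We understand that X. Xu has recently announced the analogue of Theorem 6.1 for lattices in $\mathrm{PSL}_2(\mathbb C)$; that work is not used here.

**Outline:** Section 2 collects the results we quote. Section 3 constructs the semigroup of periodic orbits, and Section 4 uses it to prove Theorem 4.5. Section 5 proves Theorem 5.1 and is independent of Sections 3 and 4. Section 6 combines these results.

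## 2. Definitions and Preliminary Results

Throughout, $F$ is a free group of finite rank at least two.

**Definition 2.1.** An endomorphism $\phi:F\to F$ is **reducible** if there is a free factorization $F=A_1*\cdots*A_k*B$, with each $A_i$ a nontrivial proper factor, such that $\phi(A_i)$ is conjugate into $A_{i+1}$ (indices mod $k$). Otherwise it is **irreducible**, and then it is injective. It is **fully irreducible** if all its iterates are irreducible, and **atoroidal** if no nontrivial conjugacy class is periodic. Its **mapping torus** is
$$F*_\phi=\langle F,t\mid txt^{-1}=\phi(x),\ x\in F\rangle .$$

A **fibration** of a group is an epimorphism to $\mathbb Z$ with finitely generated free kernel. Its **monodromy** is the resulting outer automorphism of the kernel. A group with a fibration is **free-by-cyclic**. A group is **cubulated** if it acts properly and cocompactly on a CAT(0) cube complex.

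We regard a residually finite group as a subgroup of its profinite completion, and a bar denotes closure. If $\psi:G\to\mathbb Z$ is a fibration with kernel $F$, then the kernel of $\widehat\psi:\widehat G\to\widehat{\mathbb Z}$ is $\overline F=\widehat F$. For any finitely generated $G$ and finite module $M$, we have $H^1(G;M)=H^1(\widehat G;M)$. The group is **good** if this holds in all degrees.

**Theorem 2.2.** *Let $\phi$ be irreducible and atoroidal, and $G=F*_\phi$.*

1. *$G$ is hyperbolic [Br00], [Mu20, Theorem 6.3] and cubulated [HW16]. It has cohomological dimension two and Euler characteristic zero, and its $L^2$-Betti numbers vanish [Lü02].*
2. *Every fibration of a finite index subgroup of $G$ has atoroidal irreducible monodromy [Mu21]. This monodromy is therefore fully irreducible [DKL15, Corollary B.4].*

**Theorem 2.3.** *Let $H$ be a torsion-free nonelementary cubulated hyperbolic group. Then $H$ is virtually compact special [Ag13], and the following hold.*

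1. *$H$ is good and conjugacy separable [MZ16]. In particular, $\widehat H$ is torsion-free.*
2. *Quasiconvex subgroups of $H$ and their double cosets are separable [HgW08], [Mi06].*
3. *The closure of a malnormal quasiconvex subgroup is malnormal in $\widehat H$, and $\widehat H$ contains no $\widehat{\mathbb Z}^2$ [WZ17].*
4. *Some finite index subgroup $H_1$ splits nontrivially over a malnormal quasiconvex subgroup of $H_1$ [Wi21], [AGM16].*

**Lemma 2.4.** *Let $H$ be as in Theorem 2.3. An element of $\widehat H$ that centralizes a noncyclic subgroup of $H$ is trivial, and the normalizer of $H$ in $\widehat H$ is $H$.*

*Proof.* A noncyclic subgroup contains an element $a\ne1$ and an element $h$ outside the maximal cyclic subgroup $C$ containing $a$. The group $C$ is malnormal and quasiconvex, so $\overline C$ is malnormal. An element commuting with $a$ lies in $\overline C$. If it also commutes with $h$, it lies in $\overline C\cap h\overline Ch^{-1}=1$.

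Suppose $k\in\widehat H$ normalizes $H$. By conjugacy separability, conjugation by $k$ preserves every conjugacy class of $H$. Such an automorphism is inner [MO10], so $k\in H$ by the first statement. ∎

The next result is Kielak's virtual fibring theorem, in the form that says where the fibrations lie.

**Theorem 2.5.** *Let $H$ be a cubulated hyperbolic group of cohomological dimension two with vanishing $L^2$-Betti numbers, and let $\xi\in H^1(H;\mathbb R)$. There is a finite index subgroup $H_1$ such that $\xi|_{H_1}$ is a limit of positive multiples of fibrations of $H_1$.*

*Proof.* The group $H$ is virtually RFRS [Ag08], [Ag13]. By [Ki20, Theorem 5.2], there are a finite index subgroup $H_1$ and an open set $U=-U$ in $H^1(H_1;\mathbb R)$ whose closure contains $\xi|_{H_1}$, and on which rational Novikov homology vanishes in degrees at most two. A rational class in $U$ has kernel of type $FP_2(\mathbb Q)$ [Fi24]. By Fel'dman's theorem, this kernel has rational cohomological dimension at most one [Bi81]. Being torsion-free, it is free by Dunwoody's theorem. ∎

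## 3. Periodic Orbits Generate the Mapping Torus

Let $\psi:G\to\mathbb Z$ be a fibration with kernel $F$, and let $\psi(t)=1$. Represent the monodromy by a cellular map $f:\Gamma\to\Gamma$ of a finite graph. The monoid $G^+=\{g:\psi(g)\ge0\}$ acts on the universal cover $\widetilde\Gamma$, with $F$ acting by deck transformations and $t$ by a lift of $f$. Write $C_0,C_1$ for the cellular chain groups of $\widetilde\Gamma$.

**Definition 3.1.** Choose one cell $\sigma$ from each $F$-orbit of cells, and orient it. Let $[g:\sigma]$ be the coefficient of $\sigma$ in the chain $g(\sigma)$. For $n\ge1$, the **Reidemeister trace** is the finite formal sum of conjugacy classes of $G$
$$R_n=\sum_\sigma\ \sum_{\psi(g)=n}(-1)^{\dim\sigma}\,[g:\sigma]\,\{g\}.$$
We write $R_n(g)$ for the coefficient of the class $\{g\}$.

Let $\rho$ be a representation of $G$ on a finite-dimensional vector space $V$. Define an operator $\tau$ on $\mathrm{Hom}_F(C_i,V)$ by $(\tau c)(\sigma)=\rho(t)^{-1}c(t\sigma)$. It induces the usual action of $t^{-1}$ on $H^i(F;V)$. Adding up the diagonal blocks of $\tau^n$ gives the twisted Lefschetz formula (see [Ji96]):
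$$\sum_{i=0,1}(-1)^i\operatorname{tr}\big(\tau^n\mid H^i(F;V)\big)=\sum_{\{g\}}R_n(g)\operatorname{tr}\rho(g^{-1}).\tag{3.1}$$

**Proposition 3.2.** *Suppose the monodromy is atoroidal and fully irreducible. For a suitable $f$, there is a subsemigroup $S\subset G$ that generates $G$ as a group, such that $\psi(s)\ge1$ and $R_{\psi(s)}(s)\ne0$ for all $s\in S$.*

*Proof.* By [Mu20, Corollary 2.9], we may take $f$ to be a *clean* train track map. This means that every iterate of $f$ is an immersion on each edge, the transition matrix is primitive, and the Whitehead graphs are connected. Here the Whitehead graph at a vertex joins two half-edges when some iterated image of an edge crosses the turn they form. We take $f$ to expand each edge linearly.

The iterates of $f$ have only finitely many indivisible Nielsen paths in total [BFH00, Lemma 4.2.5]. Subdivide $\Gamma$ at the orbits of their endpoints; the map stays clean. If an element $g$ with $\psi(g)\geq 1$ has two fixed points in $\widetilde\Gamma$, then each of them is an endpoint of a lift of an indivisible Nielsen path, and so is a vertex. Thus a fixed point of $g$ that is not a vertex is its only fixed point.

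Let $e$ be one of the chosen edges. For $g\in G^+$, the image $g(e)$ is an embedded edge path. Put
$$S_0=\{g\in G^+: e\subset g(e)\},$$
and let $S\subset S_0$ consist of those $g$ for which $e$ is neither the first nor the last edge of $g(e)$. By primitivity, $S$ is nonempty. It is a two-sided ideal in the monoid $S_0$, so $S$ and $S_0$ generate the same subgroup $D$.

**Claim.** *$D=G$.*

Each edge $e'$ of $\widetilde\Gamma$ lies in $g(e)$ for some $g\in G^+$. Set $c(e')=gD$. This is well defined. Indeed, choose $h\in G^+$ with $e\subset h(e')$. If $e'$ lies in both $g_1(e)$ and $g_2(e)$, then $hg_1,hg_2\in S_0$, and so $g_1D=g_2D$.

Two edges forming a turn of a Whitehead graph lie in a common path $g(e)$, so $c$ takes the same value on them. The Whitehead graphs are connected, so $c$ is constant, with value $c(e)=D$. Hence $gD=D$ for all $g\in G^+$, which proves the claim.

Now let $s\in S$ and $n=\psi(s)$. The map $s$ has a fixed point $x$ in the interior of $e$, and therefore no other. Let $g=hsh^{-1}$ be any conjugate of $s$. Multiplying $h$ on the right by a power of $s$, we may assume $h\in G^+$. Choose $k$ with $h'=s^kh^{-1}\in G^+$. Then
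$$gh=hs,\qquad sh'=h'g,\qquad h'h=s^k,\qquad hh'=g^k .$$
So $h$ and $h'$ are inverse bijections between the fixed sets of $s$ and $g$. The only fixed point of $g$ is $y=h(x)$, and it is not a vertex because $h'(y)=x$.

If $[g:\sigma]\neq0$, then the closed cell $\sigma$ contains a fixed point of $g$, so $\sigma$ is the edge containing $y$. Near $x$, the map $h$ is a homeomorphism conjugating $s$ to $g$. Hence $[g:\sigma]=[s:e]=\pm1$. All contributions to $R_n(s)$ have the same sign, and there is at least one. ∎

The following argument is Liu's [Liu23]; see also [HK25].

**Proposition 3.3.** *Let $\psi$ and $\psi'$ be fibrations of $G$ and $H$, with $G$ conjugacy separable. Let $\Phi:\widehat G\to\widehat H$ be an isomorphism with $\widehat\psi'\Phi=\widehat\psi$. If $R_n(s)\ne0$, then $\Phi(s)$ is conjugate in $\widehat H$ to an element of $H$.*

*Proof.* Let $R_n'$ be the Reidemeister trace of $H$. Let $Q$ be a finite quotient of $\widehat G$, regarded also as a quotient of $\widehat H$ through $\Phi$. A complex representation $\rho$ of $Q$ is defined over a number field, so it can be reduced modulo almost every prime.

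For such a reduction, the left side of (3.1) depends only on $\widehat G$ and $\widehat\psi$. So the right sides of (3.1) for $G$ and $H$ agree modulo almost every prime, and hence are equal. As $\rho$ is arbitrary, $R_n$ and $R_n'$ have the same image as sums of conjugacy classes of $Q$.

In every sufficiently fine $Q$, the class of $s$ differs from the other classes occurring in $R_n$. In such a quotient, $\Phi(s)$ is conjugate to one of the finitely many classes occurring in $R_n'$. One class works for a cofinal family of quotients, and compactness finishes the proof. ∎

## 4. Profinite Isomorphisms are Integral on Homology

In this section, $G=F\rtimes\langle t\rangle$ has atoroidal fully irreducible monodromy, $\psi$ is its fibration, and $S$ is given by Proposition 3.2. The group $H$ is finitely presented and $\Phi:\widehat G\to\widehat H$ is an isomorphism. We use $\Phi$ to identify the finite quotients of $G$ and $H$.

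Let $L$ and $L'$ be the first homology groups of $G$ and $H$ modulo torsion, and let $b$ be their common rank. Write $[g]\in L$ for the class of $g\in G$. Let $A:\widehat L\to\widehat L'$ be the isomorphism induced by $\Phi$. We must show that $A(L)=L'$.

**Definition 4.1.** For a field $k$, let $\mathbb T(k)=\mathrm{Hom}(L,k^\times)$. For a finite quotient $Q$ of $G$, the **jump locus** is
$$V_Q(k)=\{\xi\in\mathbb T(k):H^1(G;k[Q]\otimes\xi)\ne0\}.$$
Define $\mathbb T'$ and $V'_Q$ likewise for $H$. We omit $k$ when $k=\overline{\mathbb Q}\subset\mathbb C$. For $z=(z_1,\dots,z_b)\in\mathbb T^b$, put
$$Z_Q(z)=\{\alpha\in\mathbb T: z_i\alpha\in V_Q\text{ for all }i\}.$$

Nonvanishing of $H^1$ is a rank condition on the coboundary matrices of a presentation. So $V_Q(k)$ is cut out by integer Laurent polynomials that do not depend on $k$. The set $V_Q$ grows when $Q$ is replaced by a finer quotient.

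If $k$ is algebraic over a finite field, then every $\xi'\in\mathbb T'(k)$ has finite image and extends to $\widehat L'$. Since $H^1$ with finite coefficients is a profinite invariant,
$$\xi'\in V'_Q(k)\iff \xi'\circ A\in V_Q(k).\tag{4.1}$$

**Lemma 4.2.** *Let $K$ be a number field and $\Lambda\le K^\times$ a finitely generated torsion-free subgroup. Given nontrivial $\delta_1,\dots,\delta_m\in\widehat\Lambda$, there are infinitely many primes of $K$ modulo which every $\delta_j$ is nontrivial.*

*Proof.* The homomorphisms $h:\Lambda\to\mathbb Z$ with $\widehat h(\delta_j)=0$ form a proper direct summand of $\mathrm{Hom}(\Lambda,\mathbb Z)$. So there is an $h$ with $\widehat h(\delta_j)\ne0$ for all $j$.

By Kummer theory, there is a constant $c$ such that, for every $n$, the index of
$$\mathrm{Gal}\big(K(\mu_n,\Lambda^{1/n})/K(\mu_n)\big)\le\mathrm{Hom}(\Lambda,\mu_n)$$
divides $c$ [PS19, Theorem 1.1]. Choose $n$ with $c\,\widehat h(\delta_j)\not\equiv0\pmod n$ for all $j$, and identify $\mu_n$ with $\mathbb Z/n$. By Chebotarev's theorem, infinitely many primes of $K(\mu_n)$ have $n$-th power residue symbol equal to $ch$ on $\Lambda$. The symbol factors through the residue field, so every $\delta_j$ is nontrivial modulo these primes. ∎

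**Lemma 4.3.** *If $A(L)\ne L'$, then there is a nonzero $v\in L$ with the following property. Whenever $z\in\mathbb T^b$ is a torsion point and $Z_Q(z)$ is finite, $\alpha(v)$ is a root of unity for all $\alpha\in Z_Q(z)$.*

*Proof.* Let $M$ be the group of those $\eta\in\mathrm{Hom}(L,\mathbb Z)$ for which $\widehat\eta\circ A^{-1}$ takes integer values on $L'$. Suppose $M$ has finite index. Then it is all of $\mathrm{Hom}(L,\mathbb Z)$, because $\mathbb Q\cap\widehat{\mathbb Z}=\mathbb Z$. So $A^{-1}$ is an integer matrix that is invertible over $\widehat{\mathbb Z}$, and $A(L)=L'$. Therefore $M$ has infinite index, and it annihilates some nonzero $v\in L$.

Let $z$ be torsion and $Z=Z_Q(z)$ finite. Put $z_i'=z_i\circ A^{-1}$, and let $Z'\subset\mathbb T'$ be the set defined from $V'_Q$ and $z'$ in the same way. Both sets are defined by equations over a cyclotomic ring. By (4.1), composition with $A$ is a bijection between the solutions of the two systems over the algebraic closure of any residue field.

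Modulo almost every prime, the solutions of the first system are exactly the reductions of the points of $Z$. Hence $Z'$ has at most $|Z|$ points, and the corresponding statement holds for the second system. Let $K$ be a number field containing all values of the points of $Z$ and $Z'$, and of the $z_i$. Fix $\alpha\in Z$. For almost every prime $\mathfrak p$ of $K$, there is a $\beta\in Z'$ with
$$\alpha\equiv\beta\circ A\pmod{\mathfrak p}.$$

Let $w$ be the number of roots of unity in $K$. The values of $\alpha^w$ and of all the $\beta^w$ generate a torsion-free group $\Lambda$. Suppose that $\alpha^w\neq\beta^w\circ A$, as maps $L\to\widehat\Lambda$, for every $\beta\in Z'$. For each $\beta$, choose a nontrivial value $\delta_\beta$ of the quotient of these two maps. Lemma 4.2 then contradicts the congruence above.

So $\alpha^w=\beta^w\circ A$ for some $\beta$. It follows that $h\circ\alpha^w\in M$ for every $h\in\mathrm{Hom}(\Lambda,\mathbb Z)$. Thus $h(\alpha(v)^w)=0$ for every $h$, and $\alpha(v)^w=1$. ∎

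We now show that the jump loci of $G$ are too rich for such a $v$ to exist. A Laurent polynomial on $\mathbb T$ is a linear combination of monomials $\xi\mapsto\xi(u)$ with **exponents** $u\in L$. Call it **normalized** if its constant term is $1$ and all its other exponents satisfy $\psi(u)<0$. A **normalized hypersurface** $W$ is the zero set of an irreducible normalized polynomial. Let $L_W\subset L\otimes\mathbb Q$ be the span of the exponents of that polynomial. For a nonzero number $\lambda$, let $\lambda^\psi\in\mathbb T$ be the character $u\mapsto\lambda^{\psi(u)}$.

**Lemma 4.4.**

1. *Each $V_Q$ is a proper subvariety of $\mathbb T$.*
2. *For each $s\in S$, some $V_Q$ contains a normalized hypersurface $W$ with $[s]\in L_W$.*
3. *Some $V_Q$ contains a normalized hypersurface through a point $\lambda^\psi$, where $\lambda$ is an algebraic unit and $|\lambda|\ne1$.*

*Proof.* By the Wang sequence, $H^1(G;V)\ne0$ exactly when $\tau$ has eigenvalue $1$ on $H^0(F;V)$ or on $H^1(F;V)$. Twisting $V$ by $\lambda^\psi$ multiplies $\tau$ by $\lambda^{-1}$. So $V_Q$ contains only finitely many points $\lambda^\psi$, which proves (1).

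Let $\rho$ be a summand of the regular representation of $Q$. Let $D_i(\xi)$ be the determinant of $1-\tau$ on $\mathrm{Hom}_F(C_i,\rho\otimes\xi)$. This is a normalized polynomial. The part of top $\psi$-degree is multiplicative, so
$$D_1/D_0=\prod_jP_j^{m_j}$$
with distinct irreducible normalized polynomials $P_j$ and nonzero integers $m_j$. For fixed $\xi$, we have an identity of rational functions of $\lambda$:
$$\prod_jP_j(\xi\lambda^\psi)^{m_j}=\frac{\det(1-\lambda^{-1}\tau\mid H^1(F;\rho\otimes\xi))}{\det(1-\lambda^{-1}\tau\mid H^0(F;\rho\otimes\xi))}.\tag{4.2}$$
No factor on the left vanishes identically. If $\xi$ is a zero of exactly one $P_j$, then (4.2) has a zero or a pole at $\lambda=1$, and so $\xi\in V_Q$. As $V_Q$ is closed, it contains the zero set of every $P_j$.

For (2), expand in formal series of decreasing $\psi$-degree. Formula (3.1) gives
$$\sum_jm_j\log P_j(\xi)=\sum_{n\ge1}\frac1n\sum_{\{g\}}R_n(g)\operatorname{tr}\rho(g^{-1})\,\xi(g)^{-1}.$$
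Let $n=\psi(s)$. The part of $R_n$ consisting of classes with $[g]=[s]$ is nonzero. By conjugacy separability, we can choose $Q$ and $\rho$ so that the exponent $-[s]$ occurs on the right. It then occurs in some $\log P_j$, so it lies in the span of the exponents of $P_j$.

For (3), we use Hadari's theorem [Ha20]: a fully irreducible outer automorphism has a lift to a finite index subgroup of $F$ whose action on first homology has an eigenvalue off the unit circle. This gives a finite index subgroup $G_1\le G$ and an algebraic unit $\lambda$ with $|\lambda|\ne1$ and $H^1(G_1;\lambda^\psi)\ne0$. By Shapiro's lemma, $\lambda^\psi\in V_Q$, where $Q$ is the quotient by the normal core of $G_1$.

Take $\rho$ to be the regular representation and $\xi=1$. The eigenvalues of $\tau$ on $H^0$ are roots of unity, so (4.2) vanishes at $\lambda$. Hence some $P_j$ vanishes at $\lambda^\psi$. ∎

**Theorem 4.5.** *Let $G$ be free-by-cyclic with atoroidal fully irreducible monodromy, and let $H$ be finitely presented. Every isomorphism $\widehat G\to\widehat H$ carries $H_1(G;\mathbb Z)/\mathrm{torsion}$ onto $H_1(H;\mathbb Z)/\mathrm{torsion}$.*

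*Proof.* Suppose not, and let $v$ be given by Lemma 4.3. Let $W_1\ni\lambda^\psi$ be given by Lemma 4.4(3), and pick a nonzero $e_1\in L\cap L_{W_1}$.

The classes $[s]$ with $s\in S$ form a semigroup that generates $L$, so they are Zariski dense in $L\otimes\mathbb Q$. We can therefore choose $e_2,\dots,e_b$ among them so that $e_1,\dots,e_b$ is a basis of $L\otimes\mathbb Q$ and
$$v=\sum r_ie_i\quad\text{with }r_1\ne0.$$
By Lemma 4.4(2), there are normalized hypersurfaces $W_2,\dots,W_b$ with $e_i\in L_{W_i}$. Choose $Q$ so that $V_Q$ contains all the $W_i$. Consider the irreducible variety $Y=W_1\times\cdots\times W_b\times\mathbb T$, of dimension $b^2$, and the map
$$\pi:Y\to\mathbb T^b,\qquad \pi(w_1,\dots,w_b,\alpha)=(w_1\alpha^{-1},\dots,w_b\alpha^{-1}).$$

**Claim.** *The map $\pi$ is dominant.*

Let $P(\xi)=\sum c_u\xi(u)$ define a normalized hypersurface $W$. At a smooth point $w\in W$, the conormal direction, translated to the identity, is $\sum c_uw(u)\,u\in L\otimes\overline{\mathbb Q}$.

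Suppose a linear functional $\eta$ kills all these vectors. Then $\sum c_u\eta(u)\xi(u)$ vanishes on $W$, so it is divisible by $P$. Its Newton polytope lies in that of $P$, so it is a constant multiple of $P$. Its constant term is zero, so $\eta$ kills $L_W$. Thus the span of the conormals contains $L_W$.

The vectors $e_i\in L_{W_i}$ are independent. By multilinearity of the determinant, there are smooth points $w_i\in W_i$ with independent conormals. The differential of $\pi$ is invertible at $(w_1,\dots,w_b,1)$, and the claim follows.

The variety $V_Q^b\times\mathbb T$ has dimension $b^2$ by Lemma 4.4(1). So $Z_Q(z)$ is finite for generic $z$. Hence, for all torsion points $z$ in a dense open subset of $\mathbb T^b$, the fibre $\pi^{-1}(z)$ is nonempty and $\alpha(v)$ is a root of unity on it.

Let $Y^*\subset\mathbb T^b\times\overline{\mathbb Q}^\times$ be the closure of the image of $(\pi,\alpha(v))$. It is an irreducible hypersurface whose torsion points have dense projection to $\mathbb T^b$, so they are dense in $Y^*$. By Laurent's theorem [La84], $Y^*$ is a torsion translate of a subtorus. So there are $m\in\mathbb Z$ and $v_i\in L$, not all zero, such that
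$$\alpha(v)^m\prod_i(w_i\alpha^{-1})(v_i)=1\quad\text{on }Y.$$
Dominance of $\pi$ gives $m\ne0$.

The variables $\alpha,w_1,\dots,w_b$ are independent. So $mv=\sum v_i$, each function $w\mapsto w(v_i)$ is a constant $c_i$ on $W_i$, and $\prod c_i=1$. If $v_i\ne0$, then the polynomial of $W_i$ divides a binomial with exponents $0$ and $v_i$, so $L_{W_i}=\mathbb Qv_i$. It follows that $v_i=mr_ie_i$ for every $i$. Thus, whenever $r_i\ne0$, the function $\log|w(e_i)|$ is a constant $\kappa_i$ on $W_i$, and
$$\sum_{r_i\ne0}r_i\kappa_i=0.\tag{4.3}$$
Here $\kappa_1=\psi(e_1)\log|\lambda|$. Also $\psi(e_1)\ne0$, because $L_{W_1}$ is a line spanned by an exponent of negative degree.

Since $\lambda$ is a unit, it has a Galois conjugate $\lambda'$ with $|\lambda'|\ne|\lambda|$. The variety $V_Q$ is defined over $\mathbb Q$. So it contains a Galois conjugate of $W_1$ that passes through $(\lambda')^\psi$ and has the same exponents. Repeat the argument with this hypersurface in place of $W_1$, keeping $W_2,\dots,W_b$ and all the $e_i$. We get (4.3) again, with $\kappa_1$ changed and all the other terms the same. This contradicts $r_1\ne0$. ∎

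## 5. Pointwise Discrete Semigroups are Discrete

**Theorem 5.1.** *Let $H$ be a torsion-free nonelementary cubulated hyperbolic group. Let $S\subset\widehat H$ be a subsemigroup that generates a finitely generated dense subgroup $G$. If each element of $S$ is conjugate into $H$, then a finite index subgroup of $G$ is conjugate into $H$.*

A closed subsemigroup of a profinite group is a subgroup, so $S$ is dense. We first check that the hypotheses pass to open subgroups.

**Lemma 5.2.** *Let $U\le\widehat H$ be open. Then $S\cap U$ is dense in $U$ and generates a finite index subgroup of $G$. Each of its elements is conjugate in $U$ into $H\cap U$.*

*Proof.* Density is clear, and the last statement follows from $\widehat H=UH$.

Let $N\le U$ be open and normal in $\widehat H$, and put $D=\langle S\cap N\rangle$. If $s,s'\in S$ lie in the same coset of $N$, choose $s^*\in S$ with $s^*s\in N$. Then $s^{-1}s'=(s^*s)^{-1}(s^*s')\in D$. So $SD/D$ is a finite subset of $G/D$. Each element of $S$ maps it into itself, and hence permutes it. Therefore it is all of $G/D$. ∎

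By Theorem 2.3(4), we may now assume that $H$ splits nontrivially over a malnormal quasiconvex subgroup $C$. Let $T$ be the Bass–Serre tree, with an invariant orientation of its edges. It has no leaves. It is not a line, since otherwise $C$ would be normal, hence trivial, and $H$ would be elementary.

For an open normal subgroup $N\le\widehat H$, let $\Gamma_N=(H\cap N)\backslash T$. This is a finite graph on which $\widehat H$ acts. As $C$ is separable, the graphs $\Gamma_N$ eventually have no leaves and have a vertex of valence at least three. So they eventually have rank at least two. Passing to characteristic covers, the subgroups $N$ with $\operatorname{rank}\Gamma_N\ge3$ are cofinal. We use only such $N$.

Fix a prime $p$. We need two kinds of profinite graph; see [Ri17] for background.

- Let $\widehat T=\varprojlim\Gamma_N$. Its edge set is $\widehat H/\overline C$.
- Let $T_N$ be the inverse limit of the finite regular covers of $\Gamma_N$ of $p$-power degree. The pro-$p$ completion $\mathbf F_N$ of $\pi_1\Gamma_N$ acts freely on $T_N$, with quotient $\Gamma_N$.

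The natural surjection $H\cap N\to\pi_1\Gamma_N$ extends to $N\to\mathbf F_N$. Its kernel is normal in $\widehat H$, and $T_N$ is the quotient of $\widehat T$ by this kernel. So we have $\widehat H$-equivariant maps $\widehat T\to T_N\to\Gamma_N$.

Let $X$ be $\widehat T$ or $T_N$, with vertex set $\mathcal V$ and edge set $\mathcal E$. Chains on $X$ will be $\mathbb Z_p$-valued measures on $\mathcal V$ or $\mathcal E$. The sequence
$$0\to\mathbb Z_p[[\mathcal E]]\xrightarrow{\partial}\mathbb Z_p[[\mathcal V]]\to\mathbb Z_p\to0$$
is exact. Indeed, inverse limits of compact modules are exact, and mod $p^j$ homology covers show that the inverse limit of the first homology groups is zero. So for vertices $x,y$ there is a unique chain $[x,y]$ with boundary $y-x$.

A chain is **finite** if it has finite support. A **component** of $X$ is a maximal subgraph in which any two vertices are joined by a finite path. Injectivity of $\partial$ shows that each component is an ordinary tree. The chain $[x,y]$ is finite exactly when $x$ and $y$ lie in the same component. Since $C$ is separable, $T\to\widehat T$ is injective on edges, so it embeds $T$ in a component.

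Write $Z_s$ for the closure of $\langle s\rangle$.

**Lemma 5.3.** *Suppose $s\in\widehat H$ preserves two components of $X$. Then it has the same translation length on both. If this length is positive, an element of $Z_s$ carries one axis to the other.*

*Proof.* We have $[x,sx]-[y,sy]=(1-s)[x,y]$. So the image of $[x,sx]$ in $\mathbb Z_p[[Z_s\backslash\mathcal E]]$ does not depend on $x$. It is zero if $s$ fixes a vertex.

Suppose instead that $x$ lies on the axis of $s$ in an invariant component. An element of $Z_s$ that maps one edge of this axis to another preserves the component. As it commutes with $s$, it preserves the axis and its direction. So no cancellation occurs in the image of $[x,sx]$. This image is an integer chain whose $\ell^1$-norm is the translation length, and whose support is the image of the axis.

This proves the first statement. It also shows that some element of $Z_s$ maps an edge of one axis to an edge of the other. That element carries the first component to the second, and hence the first axis to the second. ∎

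An element $s\in S$ lies in some $kHk^{-1}$, so it preserves the subtree $kT\subset\widehat T$. Let $\ell(s)$ be its translation length there. By Lemma 5.3, $s$ has translation length $\ell(s)$ on every invariant component of $\widehat T$. It also preserves the component of $T_N$ containing the image of $kT$. So it has translation length at most $\ell(s)$ on every invariant component of $T_N$.

**Lemma 5.4.** *If $kT$ and $k'T$ share two edges, then $kH=k'H$.*

*Proof.* It suffices to show that an element $k$ mapping two distinct edges of $T$ into $T$ lies in $H$. Multiplying $k$ on both sides by elements of $H$, we may assume that the edges are $C$ and $hC$, with $h\in H\smallsetminus C$, and that $k\in\overline C$.

Let $h'C$ be the image of $hC$. Then $h'\in\overline Ch\overline C\cap H$, which equals $ChC$ by Theorem 2.3(2). So for some $c\in C$, the element $c^{-1}k$ fixes both edges. It lies in $\overline C\cap h\overline Ch^{-1}$, which is trivial by Theorem 2.3(3). ∎

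The main step takes place in the free pro-$p$ groups $\mathbf F_N$.

**Proposition 5.5.** *The group $G$ preserves a component of $T_N$.*

*Proof.* The semigroup $S_N=S\cap N$ acts on $T_N$ through $\mathbf F=\mathbf F_N$. In this proof we identify its elements with their images, and take closures in $\mathbf F$. Call elements **independent** if their images in $H_1(\Gamma_N;\mathbb F_p)$ are linearly independent. This vector space has dimension at least three, and $S_N$ maps onto it. Independent elements are part of a basis of $\mathbf F$.

For a closed subgroup $P\le\mathbf F$, call a chain **$P$-finite** if its support lies in finitely many $P$-orbits. The action is free, so a $P$-orbit meets a $P'$-orbit in at most one $(P\cap P')$-orbit. Let $P_{ab}$ be the closure of $\langle a,b\rangle$. We use two facts.

(i) If $a\ne1$ and $(a-1)\mu$ is finite, then $\mu$ is $Z_a$-finite.

(ii) If $a,b$ are independent and $(a-1)\mu+(b-1)\nu$ is finite, then $\mu$ and $\nu$ are $P_{ab}$-finite.

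To prove these, recall that for any basis $(s_i)$ of $\mathbf F$, the ring $\mathbb Z_p[[\mathbf F]]$ is the ring of noncommutative power series in the elements $s_i-1$. The chain modules are free of finite rank over this ring. So the maps $\mu\mapsto(a-1)\mu$ and $(\mu,\nu)\mapsto(a-1)\mu+(b-1)\nu$ are injective. Put $P=Z_a$ in case (i) and $P=P_{ab}$ in case (ii). Both maps commute with restriction to $P$-invariant clopen sets. So $\mu$ and $\nu$ vanish on every such set that misses the support of the given finite chain. Invariant clopen sets separate $P$-orbits, and (i) and (ii) follow.

Fix a vertex $x_0$, and consider the cocycle $\delta(g)=[x_0,gx_0]$. Write $\equiv$ for equality modulo finite chains. For $s\in S_N$, choose a vertex $x_s$ in an $s$-invariant component and put $\beta_s=[x_s,x_0]$. Then
$$\delta(s)\equiv(s-1)\beta_s .$$

*Step 1: If $a,b\in S_N$ are independent, then $\beta_a-\beta_b$ is $P_{ab}$-finite.* The identity $\delta(ab)=\delta(a)+a\delta(b)$ gives
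$$(a-1)(\beta_a-\beta_{ab})+(aba^{-1}-1)\,a(\beta_b-\beta_{ab})\equiv0 .$$
Apply (ii) to the pair $a,\ aba^{-1}$.

*Step 2: The support of $\beta_a-\beta_b$ lies in finitely many $Z_a$-orbits and $Z_b$-orbits.* Choose $c\in S_N$ with $a,b,c$ independent. We have
$$\beta_a-\beta_b=(\beta_a-\beta_c)+(\beta_c-\beta_b).$$
By Step 1, the three differences are $P_{ab}$-, $P_{ac}$- and $P_{bc}$-finite, respectively. The retraction that kills $c$ shows that $P_{ab}\cap P_{ac}=Z_a$ and $P_{ab}\cap P_{bc}=Z_b$. The assertion follows.

*Step 3: There is a chain $\beta$ such that $\varepsilon(g)=\delta(g)-(g-1)\beta$ is finite for all $g\in\langle S_N\rangle$.* Fix independent $a,b\in S_N$. A measure supported on the union of two closed sets is a sum of measures supported on each. So by Step 2, $\beta_a-\beta_b=\mu_a-\mu_b$, where $\mu_a$ is $Z_a$-finite and $\mu_b$ is $Z_b$-finite. Put
$$\beta=\beta_a-\mu_a=\beta_b-\mu_b .$$

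Let $s\in S_N$ be such that $a,b,s$ are independent. Since $\beta_s-\beta=(\beta_s-\beta_a)+\mu_a$, its support lies in finitely many $Z_s$-orbits and $Z_a$-orbits. In the same way, it lies in finitely many $Z_s$-orbits and $Z_b$-orbits. As $Z_a\cap Z_b=1$, the chain $\beta_s-\beta$ is $Z_s$-finite. Hence $\varepsilon(s)\equiv(s-1)(\beta_s-\beta)$ is $Z_s$-finite.

The same conclusion holds for $as$ in place of $s$, and $\varepsilon(a)\equiv(a-1)\mu_a$ is $Z_a$-finite. So the three terms of
$$\varepsilon(as)=\varepsilon(a)+a\,\varepsilon(s)$$
are $Z_{as}$-, $Z_a$- and $Z_{asa^{-1}}$-finite, respectively. These three groups intersect pairwise trivially. The support of each term lies in the union of the other two supports, so all three terms are finite.

Finally, suppose $s'\in S_N$ and $a,b,s'$ are not independent. Then $a,b,ss'$ are independent, so $\varepsilon(s')=s^{-1}(\varepsilon(ss')-\varepsilon(s))$ is finite. The cocycle identity completes Step 3.

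*Step 4: Conclusion.* Put $\xi=x_0-\partial\beta$, so that $(g-1)\xi=\partial\varepsilon(g)$. Applying (i) with $a$ and with $b$ shows that $\xi$ is finite. Its total mass is $1$. So its image in the free $\mathbb Z_p$-module on the set of components is nonzero, and this image is $\langle S_N\rangle$-invariant. By Lemma 5.2, some component has a finite $G$-orbit.

Choose $n\ge1$ such that $a^n$ and $b^n$ preserve every component in this orbit. Let $x$ and $y$ be vertices of two such components. Then $(a^n-1)[x,y]$ and $(b^n-1)[x,y]$ are finite. By (i), $[x,y]$ is finite. So the orbit consists of one component. ∎

*Proof of Theorem 5.1.* We first find an invariant component of $\widehat T$. Let $\Sigma\subset S$ be a finite generating set of $G$. Let $d\geq 1$ be an upper bound for $\ell(a)$ and $\ell(ab)$, for all $a,b\in\Sigma$.

Consider the action of $G$ on the tree given by Proposition 5.5. If the minimal displacement sets of $a$ and $b$ are at distance $r>0$, then $ab$ has translation length at least $2r$. So the $d$-neighbourhoods of the minimal displacement sets of the elements of $\Sigma$ intersect pairwise. By Helly's theorem for trees, they have a common vertex. Each element of $\Sigma$ moves this vertex at most $3d$.

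Projecting, we get a vertex of $\Gamma_N$ with the same property. The bound $3d$ does not depend on $N$. By compactness, some vertex of $\widehat T$ is joined to each of its $\Sigma$-translates by a path of length at most $3d$. So $G$ preserves a component $Y$ of $\widehat T$.

Let $s\in S$ with $\ell(s)>0$, and let $A_s\subset Y$ be its axis. Choose $k$ with $s\in kHk^{-1}$. By Lemma 5.3, $A_s\subset zkT$ for some $z\in Z_s$. Put $k_s=zk$. Then
$$A_s\subset k_sT\qquad\text{and}\qquad s\in k_sHk_s^{-1}.$$

We claim that $k_aH=k_bH$ for any two such elements $a,b$. If their axes share two edges, this is Lemma 5.4. Otherwise, for large $n$, the element $a^nb^n\in S$ is hyperbolic on $Y$, and its axis shares long segments with both $A_a$ and $A_b$. Applying Lemma 5.4 twice proves the claim. So one conjugate $kHk^{-1}$ contains every $s\in S$ with $\ell(s)>0$.

Fix $N$. Vertex stabilizers map trivially to $\mathbf F_N$. So every $s\in S\cap N$ with nonzero image in $H_1(\Gamma_N;\mathbb F_p)$ has $\ell(s)>0$. Any other $s\in S\cap N$ can be written as $s_0^{-1}(s_0s)$, where $s_0$ and $s_0s$ are elements of $S\cap N$ with nonzero image. Therefore $\langle S\cap N\rangle\le kHk^{-1}$. This subgroup has finite index in $G$ by Lemma 5.2. ∎

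## 6. Profinite Isomorphisms are Discrete

**Theorem 6.1.** *Let $\phi:F\to F$ be an irreducible atoroidal endomorphism and $G=F*_\phi$. Let $H$ be a free-by-cyclic group or a cubulated hyperbolic group of cohomological dimension two. If $\Phi:\widehat G\to\widehat H$ is an isomorphism, then $\Phi(G)=kHk^{-1}$ for some $k\in\widehat H$. In particular, $G\cong H$.*

*Proof.* The group $H$ is not cyclic, since $\widehat G$ is nonabelian. Suppose $H$ is free-by-cyclic. Then it is hyperbolic, as observed in [HK25]. Indeed, otherwise a nontrivial element of the fibre commutes with an element outside the fibre [Br00]. These two elements generate a closed subgroup $\widehat{\mathbb Z}^2$ of $\widehat H\cong\widehat G$, contrary to Theorem 2.3(3). By [HW15], $H$ is cubulated.

So in both cases $H$ is a cubulated hyperbolic group of cohomological dimension two. Say that finite index subgroups $G_i\le G$ and $H_i\le H$ *correspond* if $\Phi(\overline G_i)=\overline H_i$. Corresponding subgroups have the same first Betti number, so $b_1^{(2)}(H)=0$ by Lück approximation [Lü02]. Goodness gives $\chi(H)=\chi(G)=0$, and hence $b_2^{(2)}(H)=0$. Thus Theorem 2.5 applies to $G$, to $H$, and to their finite index subgroups.

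*Matching fibrations.* Choose a finite index subgroup $G_0\le G$ with a fibration $\psi_0$, and let $H_0$ correspond to it. By Theorems 2.2(2) and 4.5, $\Phi$ carries $\psi_0$ to an integral class $\psi_0'$ of $H_0$. Choose a finite index subgroup $H_1\le H_0$ on which $\psi'_0$ is a limit of positive multiples of fibrations, and let $G_1$ correspond to it.

The restriction of $\psi_0$ to $G_1$ is a multiple of a fibration. So Theorem 4.5 applies again, and $\Phi$ identifies $H^1(G_1;\mathbb Z)$ with $H^1(H_1;\mathbb Z)$. Take a fibration $\psi'$ of $H_1$ whose ray is close to that of $\psi_0'$. The corresponding class $\psi$ of $G_1$ has finitely generated kernel, since this is an open condition [BNS87]. The kernel is finitely presented [FH99], and hence free [Bi81]. So $\psi$ and $\psi'$ are fibrations with $\widehat\psi'\Phi=\widehat\psi$ on $\widehat G_1$.

*Finding a conjugator.* By Theorem 2.2(2), Proposition 3.2 applies to $\psi$ and gives a semigroup $S$ that generates $G_1$. By Proposition 3.3, every element of $\Phi(S)$ is conjugate in $\widehat H_1$ into $H_1$. Now apply Theorem 5.1. After composing $\Phi$ with conjugation by an element of $\widehat H_1$, we have $\Phi(G_2)\le H_1$ for some finite index subgroup $G_2\le G_1$. We may take $G_2$ to be normal in $G$. Let $H_2$ correspond to $G_2$. Then $H_2$ is normal in $H$, and $\Phi(G_2)\le H_2$.

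The image of $G_2\cap\ker\psi$ is a finitely generated subgroup of the free group $H_2\cap\ker\psi'$, and it is dense in the profinite topology of that group. By Marshall Hall's theorem, the two groups are equal. Also $\psi(G_2)=\psi'(H_2)$, because these subgroups of $\mathbb Z$ have the same closure in $\widehat{\mathbb Z}$. Hence $\Phi(G_2)=H_2$.

For $g\in G$, write $\Phi(g)=hk$ with $h\in H$ and $k\in\overline H_2$. Both $\Phi(g)$ and $h$ normalize $H_2$, so $k\in H_2$ by Lemma 2.4. Therefore $\Phi(G)\le H$. This subgroup contains $H_2$ and maps onto $\widehat H/\overline H_2=H/H_2$, so it equals $H$. ∎

**Corollary 6.2.** *For $G$ as above, the natural map $\mathrm{Out}(G)\to\mathrm{Out}(\widehat G)$ is an isomorphism. If $\widehat G$ is the profinite completion of the mapping torus of an automorphism $\phi'$, then $\phi'$ is irreducible and atoroidal.*

*Proof.* The map is surjective by Theorem 6.1 with $H=G$, and injective by Lemma 2.4. The second statement follows from Theorems 6.1 and 2.2(2). ∎

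**Corollary 6.3.** *Let $\phi,\phi'\in\mathrm{Out}(F)$, with $\phi$ atoroidal and fully irreducible. If they are conjugate in $\mathrm{Out}(F/K)$ for every characteristic finite index subgroup $K\le F$, then they are conjugate in $\mathrm{Out}(F)$.*

*Proof.* By compactness, $\phi$ and $\phi'$ are conjugate in $\mathrm{Out}(\widehat F)$. This gives an isomorphism
$$\widehat F\rtimes_\phi\widehat{\mathbb Z}\to\widehat F\rtimes_{\phi'}\widehat{\mathbb Z}$$
that commutes with the projections to $\widehat{\mathbb Z}$. Composing with an inner automorphism preserves this property. By Theorem 6.1, we get an isomorphism $F\rtimes_\phi\mathbb Z\to F\rtimes_{\phi'}\mathbb Z$ that commutes with the projections to $\mathbb Z$. Its restriction to $F$ conjugates $\phi$ to $\phi'$. ∎

**Example 6.4.** Let $B=F\rtimes_\phi\langle t\rangle$, where $\phi$ is an atoroidal automorphism, and let $D=B*_{\langle t\rangle}B'$ be its double along $t$. Then $D$ is the mapping torus of the reducible automorphism $\phi*\phi$ of $F*F$. It is hyperbolic [BF92] and cubulated [HW15].

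For $\lambda\in\widehat{\mathbb Z}$, the identity on $B$ and conjugation by $t^\lambda$ on $B'$ define an automorphism of $\widehat D$. By Lemma 2.4, it is inner only when $\lambda=0$. So $\mathrm{Out}(\widehat D)$ is uncountable, and the conclusion of Theorem 6.1 fails for $G=H=D$.

## References

[Ag08] I. Agol, Criteria for virtual fibering, *J. Topol.* 1 (2008).

[Ag13] I. Agol, The virtual Haken conjecture, *Doc. Math.* 18 (2013).

[AGM16] I. Agol, D. Groves, J. Manning, An alternate proof of Wise's malnormal special quotient theorem, *Forum Math. Pi* 4 (2016).

[BF92] M. Bestvina, M. Feighn, A combination theorem for negatively curved groups, *J. Differential Geom.* 35 (1992).

[BFH00] M. Bestvina, M. Feighn, M. Handel, The Tits alternative for $\mathrm{Out}(F_n)$ I, *Ann. of Math.* 151 (2000).

[Bi81] R. Bieri, *Homological dimension of discrete groups*, 2nd ed., Queen Mary College, 1981.

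[BNS87] R. Bieri, W. Neumann, R. Strebel, A geometric invariant of discrete groups, *Invent. Math.* 90 (1987).

[BRW17] M. Bridson, A. Reid, H. Wilton, Profinite rigidity and surface bundles over the circle, *Bull. Lond. Math. Soc.* 49 (2017).

[Br00] P. Brinkmann, Hyperbolic automorphisms of free groups, *Geom. Funct. Anal.* 10 (2000).

[CS97] C. Corrales-Rodrigáñez, R. Schoof, The support problem and its elliptic analogue, *J. Number Theory* 64 (1997).

[DKL15] S. Dowdall, I. Kapovich, C. Leininger, Dynamics on free-by-cyclic groups, *Geom. Topol.* 19 (2015).

[FH99] M. Feighn, M. Handel, Mapping tori of free group automorphisms are coherent, *Ann. of Math.* 149 (1999).

[Fi24] S. Fisher, Improved algebraic fibrings, *Compos. Math.* 160 (2024).

[Ha20] A. Hadari, Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers, *Geom. Topol.* 24 (2020).

[HW15] M. Hagen, D. Wise, Cubulating hyperbolic free-by-cyclic groups: the general case, *Geom. Funct. Anal.* 25 (2015).

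[HW16] M. Hagen, D. Wise, Cubulating hyperbolic free-by-cyclic groups: the irreducible case, *Duke Math. J.* 165 (2016).

[HgW08] F. Haglund, D. Wise, Special cube complexes, *Geom. Funct. Anal.* 17 (2008).

[HK25] S. Hughes, M. Kudlinska, On profinite rigidity amongst free-by-cyclic groups I: the generic case, *Proc. Lond. Math. Soc.* 130 (2025).

[Ji96] B. Jiang, Estimation of the number of periodic orbits, *Pacific J. Math.* 172 (1996).

[Ki20] D. Kielak, Residually finite rationally solvable groups and virtual fibring, *J. Amer. Math. Soc.* 33 (2020).

[La84] M. Laurent, Équations diophantiennes exponentielles, *Invent. Math.* 78 (1984).

[Liu23] Y. Liu, Finite-volume hyperbolic 3-manifolds are almost determined by finite quotient groups, *Invent. Math.* 231 (2023).

[Lü02] W. Lück, *$L^2$-invariants: theory and applications to geometry and K-theory*, Springer, 2002.

[Mi06] A. Minasyan, Separable subsets of GFERF negatively curved groups, *J. Algebra* 304 (2006).

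[MO10] A. Minasyan, D. Osin, Normal automorphisms of relatively hyperbolic groups, *Trans. Amer. Math. Soc.* 362 (2010).

[MZ16] A. Minasyan, P. Zalesskii, Virtually compact special hyperbolic groups are conjugacy separable, *Comment. Math. Helv.* 91 (2016).

[Mu20] J. P. Mutanguha, Irreducible nonsurjective endomorphisms of $F_n$ are hyperbolic, *Bull. Lond. Math. Soc.* 52 (2020); arXiv:1908.08214.

[Mu21] J. P. Mutanguha, Irreducibility of a free group endomorphism is a mapping torus invariant, *Comment. Math. Helv.* 96 (2021); arXiv:1910.04285.

[PS19] A. Perucca, P. Sgobba, Kummer theory for number fields and the reductions of algebraic numbers, *Int. J. Number Theory* 15 (2019).

[Ri17] L. Ribes, *Profinite graphs and groups*, Springer, 2017.

[WZ17] H. Wilton, P. Zalesskii, Distinguishing geometries using finite quotients, *Geom. Topol.* 21 (2017).

[Wi21] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Stud. 209, 2021.

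[Zi14] B. Zilber, A curve and its abstract Jacobian, *Int. Math. Res. Not.* (2014).
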